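# Norm inflation in polynomial time for the nonlinear Klein–Gordon equation with weak nonlinearity and unit mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost global stability fails for the cubic nonlinear Klein–Gordon equation (NKGE) with mass one on the circle of length $2\pi$. For almost every mass, solutions of size $\varepsilon$ in a sufficiently high Sobolev norm are known to stay of size $\varepsilon$ for any prescribed polynomial time. For mass one and every large $s$, we construct smooth solutions of size $\varepsilon$ in $H^s\times H^{s-1}$ which reach the size $1/\varepsilon$, even in a weaker norm, before the time $\varepsilon^{-700}$. The exponent does not depend on $s$. The energy moves along the modes $1,7,41,239,\dots$ given by a Pell equation, and is steered by a chaotic subsystem of low modes. As a consequence, the uniform spectral error bounds known for time-splitting methods up to the time $O(1/\varepsilon^2)$ do not extend to all polynomial times, for these or any other Fourier methods.

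**Key words.** nonlinear Klein–Gordon equation, long-time dynamics, exceptional mass, Birkhoff normal form, Arnold diffusion, uniform error bounds

**AMS subject classifications.** 35L70, 37J40, 37K55, 65M15, 65M70

## 1. Introduction

This paper concerns the NKGE with weak cubic nonlinearity
$$\partial_{tt}u-\partial_{xx}u+u+\varepsilon^2u^3=0,\qquad x\in\Omega=(0,2\pi),\quad t>0,\tag{1.1}$$
with periodic boundary conditions, real data of size $O(1)$ and $0<\varepsilon\ll1$. The substitution $w=\varepsilon u$ leads to the case $m=1$ of the small data problem
$$\partial_{tt}w-\partial_{xx}w+mw+w^3=0.\tag{1.2}$$
Smooth solutions are global, and the issue is the size of $\|\mathbf w\|_s:=\|w\|_{H^s}+\|\partial_tw\|_{H^{s-1}}$ for large $s$.

Bao, Feng and Su [6] proved uniform error bounds for the time-splitting Fourier method applied to (1.1) up to the time $O(1/\varepsilon^2)$. Bao, Cai and Feng [5] improved the temporal error to $O(\varepsilon^2\tau^2)$, up to a cut-off term. Both analyses assume that a high Sobolev norm of $u$ is bounded independently of $\varepsilon$, and any extension to longer times depends on how long this remains true.

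For almost every $m>0$ it remains true for all polynomial times. Following Bourgain [8], it was shown in [2, 3, 4] that for every $A$, all $s\ge s_0(A)$ and small $\varepsilon$,
$$\|\mathbf w(0)\|_s\le\varepsilon\quad\Longrightarrow\quad\|\mathbf w(t)\|_s\le C\varepsilon\quad\text{for }|t|\le\varepsilon^{-A}.\tag{1.3}$$
This is called almost global stability. See [12] for numerical counterparts under non-resonance conditions, and [14] for longer times and for weaker bounds valid for every mass. Bambusi, Delort, Grébert and Szeftel [3] ask what happens when the mass is in the excluded null set. Resonances at $m=1$ have been noticed, for example in [22], but to my knowledge it was not known whether (1.3) fails for (1.2) at any $m>0$. Known constructions of Sobolev norm growth on the circle modify the linear operator [9, 16]. Those for the cubic Schrödinger equation on the two-torus [13, 18] use four-wave resonances, which have no nontrivial analogue here.

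The aim of this paper is to show that (1.3) fails for $m=1$. The modes with $j^2+1=2q^2$ form an infinite chain of exact resonances. Two effects oppose a cascade along this chain: the nonlinear frequency shift detunes the resonances, and the dependence of the frequencies on the actions traps the motion near each of them. We compensate the detuning of each high resonance with its own block of low modes. We overcome the trapping with a horseshoe in two further low blocks, whose itinerary controls all resonant phases at once.

The steering is a form of Arnold's mechanism [1] in the a priori chaotic setting [15]. Horseshoes in normal forms of wave equations were constructed in [17]. We also use rational normal forms in the spirit of [7], and the tree recursion of [10].

The main result is stated in section 2. Section 3 studies the resonances and the Birkhoff normal form, and section 4 contains the construction. Section 5 gives consequences for error bounds and other settings, and section 6 concludes. We write $a\asymp b$ when $a/b$ lies between two positive constants.

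## 2. Reformulation and main result

### 2.1. Hamiltonian formulation

We work with odd solutions, that is, with the Dirichlet problem on $(0,\pi)$. Let $m=1$ and $w=\rho u$, with an amplitude $\rho$ to be chosen. With $\omega_j=\sqrt{1+j^2}$, write
$$u=\sum_{j\ge1}\omega_j^{-1/2}(z_j+\bar z_j)\sin jx,\qquad \partial_tu=-\mathrm i\sum_{j\ge1}\omega_j^{1/2}(z_j-\bar z_j)\sin jx .$$
Then $\mathrm i\,\partial_tz_j=\partial_{\bar z_j}H$, where
$$H=H_2+\frac{\rho^2}{8\pi}\int_0^{2\pi}u^4\,dx,\qquad H_2=\sum_j\omega_j|z_j|^2 .$$
The space $\ell^2_s$ has the norm $\|z\|_s^2=\sum j^{2s}|z_j|^2$, so that $\|\mathbf w\|_{s+1/2}\asymp\rho\|z\|_s$. We put
$$z_j=\sqrt{I_j}\,e^{-\mathrm i\theta_j},\qquad y_j=I_j/\omega_j,\qquad M=\sum_j y_j,\qquad \{F,G\}=\partial_\theta F\cdot\partial_IG-\partial_IF\cdot\partial_\theta G .$$
The monomial $\prod z_j^{a_j}\bar z_j^{b_j}$ has the *harmonic* $k=a-b$, of *length* $|k|=\sum|k_j|$. It is *resonant* if $k\cdot\omega=0$. We denote by $z^k$ the monomial of least degree with harmonic $k$, and set
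$$y^{[k]}=\prod_j y_j^{|k_j|/2},\qquad S(k)=\sum_j k_j/\omega_j .$$

### 2.2. Norm inflation in polynomial time

**Theorem 2.1.** *There is $s_0$ with the following property. For every $s\ge s_0$ and every sufficiently small $\varepsilon>0$, equation (1.2) with $m=1$ has a $C^\infty$ solution, odd in $x$, such that*
$$\|\mathbf w(0)\|_s\le\varepsilon,\qquad \|\mathbf w(T)\|_{0.99s}\ge\frac1\varepsilon\quad\text{for some }0<T\le\varepsilon^{-700}.$$

*Remark 2.1.* The point is that the exponent of $T$ is independent of $s$. Thus (1.3) is false for $A=700$ and all large $s$. It stays false if the solution may lose a fixed number of derivatives, or if $C\varepsilon$ is replaced by $1$.

*Remark 2.2.* The data depend on $\varepsilon$ and $s$. The numbers $700$ and $0.99$ are not optimized.

## 3. Resonances and the Birkhoff normal form

In this section, we normalize $H$ to a fixed high order and compute the two resonant coefficients that matter. Fix $R=100$ and $r=6R$.

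### 3.1. The resonances

Each $\omega_j$ with $j\ge1$ equals $q\sqrt D$ with $q\in\mathbb N$ and a squarefree $D>1$. Modes with the same $D$ form a *family*. With $\eta=3+2\sqrt2$, the family $D=2$ consists of the modes $j_n$, $n\ge0$, where
$$\omega_{j_n}\pm j_n=\eta^{\pm(n+1/2)} .$$
We call $n$ the *level*, and a subscript $n$ will stand for $j_n$. A vector $k$ supported on this family is identified with the polynomial $\sum k_nX^n$. Put
$$\alpha^n=X^n(1-6X+X^2),\qquad \beta^n=(1+X)\alpha^n=X^n(1-5X-5X^2+X^3).$$
Both are resonant, because $\eta^{\pm1}$ are the roots of $1-6X+X^2$. Since $1/\omega_n=2\eta^{-n-1/2}+O(\eta^{-3n})$, we also have $S(\beta^n)=O(\omega_n^{-3})$.

Fix an integer $g$ with $\eta^g>3r^2$. We cut a vector $k$ into *clusters*: first by family, and then, in the family $D=2$, at every run of at least $g$ levels where $k$ vanishes. If $|k|\le r$, a cluster in this family spans fewer than $rg$ levels.

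**Lemma 3.1.** *(i) If $k$ is resonant and $|k|\le r$, each cluster is resonant and has length at least $5$. A cluster with $D=2$ and no level below $g$ is a multiple of $1-6X+X^2$.*

*(ii) The nonzero multiples of $1-6X+X^2$ of length less than $14$ are $\pm\alpha^n$ (length $8$) and $\pm\beta^n$ (length $12$).*

*(iii) There is $n_*\ge13g$ such that $|S(k)|\ge\omega_n^{-25r-1}$ whenever $0<|k|\le25r$ and $k$ is supported on levels in $[n_*,n]$.*

*Proof.* (i) Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$, so each family is resonant separately. In a family, the numbers $j+\omega_j$ are the positive odd powers of a unit $e^\vartheta$ with $\cosh\vartheta\ge\sqrt2$. Consecutive frequencies therefore have ratio greater than $\cosh2\vartheta\ge3$, which excludes relations of length at most $4$.

Suppose that $k$ vanishes on the levels $n-g,\dots,n-1$, and let $X^nc(X)$ be its part on the levels $\ge n$. This part contributes $\frac12\big(c(\eta)\eta^{n+1/2}+c(1/\eta)\eta^{-n-1/2}\big)$ to $k\cdot\omega$, and the lower levels contribute at most $r\eta^{n-g}$. As $|c(1/\eta)|\le r$, we get $|c(\eta)|\le3r\eta^{-g}$. The integer $c(\eta)c(1/\eta)$ then has modulus less than $1$. Hence $c(\eta)=c(1/\eta)=0$, which proves (i).

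(ii) The two extreme terms of $(1+X^2)c$ cannot cancel against $6Xc$, so $(1-6X+X^2)c$ has length at least $4|c|+4$. The cases $|c|\le2$ are checked directly.

(iii) We have $\omega_n=\sqrt2\,q_n$, where $q_n$ is the Pell number of index $2n+1$. By Carmichael's theorem [11], every Pell number of index greater than $12$ has a prime factor dividing no earlier Pell number. These primes are distinct, so they exceed $25r$ for $n\ge n_*$. The prime of the top level of $k$ shows that $\sum k_n/q_n\ne0$, and the denominator of this rational number gives the bound. $\square$

For indices $j_1,\dots,j_d$, let $j^*$ be the third largest. The *selection rule* is the condition that $\pm j_1\pm\dots\pm j_d=0$ for some signs.

**Lemma 3.2.** *Under the selection rule, any sum $\pm\omega_{j_1}\pm\dots\pm\omega_{j_d}$ is zero or has modulus at least $c(j^*)^{-a}$, where $c,a>0$ depend only on $d$.*

*Proof.* A nonzero number $b+\sum\pm\omega_{j_i}$ with $b\in\mathbb Z$ is an algebraic integer of degree at most $2^d$. Taking its norm bounds it below by $(Cj)^{-2^d}$, where $j$ bounds $|b|$ and the indices.

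Order the indices decreasingly, so that $j_1-j_2\le dj^*$. The claim follows if $j_2\le C'(j^*)^{2^d}$, for any fixed large $C'$. Suppose $j_2$ is larger. If $\omega_{j_1}$ and $\omega_{j_2}$ have the same sign, the sum has modulus at least $1$. If not, it equals
$$\pm(j_1-j_2)+\sum_{i\ge3}\pm\omega_{j_i}+O(1/j_2),$$
without error term when $j_1=j_2$. When $j_1\neq j_2$, the main term is nonzero because all $D>1$. In both cases the norm bound applies with $j=dj^*$. $\square$

### 3.2. The normal form

Let $\mathcal P$ be the class of homogeneous polynomials of degree $d\ge4$ whose monomials obey the selection rule and whose coefficients are $O((j^*)^a)$ for some $a$. It is closed under products, Poisson brackets and deletion of monomials. For brackets, note that the contracted index takes boundedly many values, and is at most $d$ times another index in each factor. Young's inequality gives, for $P\in\mathcal P$ and $s\ge a+1$,
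$$\|\nabla P(z)\|_s\le C_s\|z\|_s\|z\|_{a+1}^{d-2}.\tag{3.1}$$

By Lemma 3.2, dividing the nonresonant monomials by $k\cdot\omega$ preserves $\mathcal P$. The usual Birkhoff iteration (cf. [4]) thus gives a composition $\mathcal T_1$ of time-one flows of Hamiltonians $\rho^{2e+2}\chi$, with $e\ge0$ and $\chi\in\mathcal P$, such that
$$H\circ\mathcal T_1=H_2+\rho^2\sum_{e=0}^{R-1}\rho^{2e}Z_{2e+4}+O(\rho^{2R+2}).\tag{3.2}$$
Here $Z_d\in\mathcal P$ is real, has degree $d$, is independent of $\rho$, and contains only resonant monomials. The remainder is estimated in Step 3 below.

By Lemma 3.1, $Z_4$ is the average of the quartic term over the angles, namely $Z_4=\frac34M^2-\frac3{16}\sum y_j^2$. We set
$$\begin{aligned}\Omega_k&=k\cdot\nabla_IZ_4=\frac32MS(k)-\frac38\sum_j\frac{k_jy_j}{\omega_j},\\ Q(k,k')&=k'\cdot\nabla_I\Omega_k=\frac32S(k)S(k')-\frac38\sum_j\frac{k_jk_j'}{\omega_j^2}.\end{aligned}\tag{3.3}$$

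### 3.3. Two resonant coefficients

The first assertion below is an instance of Voloshin's vanishing of threshold amplitudes [21]. It is the reason why we have to use resonances of order twelve.

**Lemma 3.3.** *Let $n\ge n_*$. The coefficient of $z^{\alpha^n}$ in $Z_8$ is zero. The terms $z^{\pm\beta^n}$ of $Z_{12}$ add up to $2c_*y^{[\beta^n]}\cos(\beta^n\cdot\theta)$, with an absolute constant $c_*\ne0$.*

*Proof.* Set $\rho=1$ and treat $z$ and $\bar z$ as independent formal variables. Let $c$ be the coefficient of $\bar z_nz_{n+1}^5z_{n+2}^5\bar z_{n+3}$. We solve the normalized equation with data $\bar z_n=X_0$, $z_{n+1}=X$, $z_{n+2}=Y$, and all other coordinates zero. We work modulo the monomials that do not divide $X_0X^5Y^5$.

By Lemma 3.1, a proper divisor of $\bar z_nz_{n+1}^5z_{n+2}^5$ of odd degree at least $3$, multiplied by any one variable, is never resonant. Indeed, its harmonic would be some $\pm\alpha^{n'}$, and the exponents exclude this. The solution is therefore the linear one plus the single term
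$$z_{n+3}=-\mathrm i\,c\,t\,e^{-\mathrm i\omega_{n+3}t}X_0X^5Y^5 .$$
Applying $\mathcal T_1$ gives a formal solution $u$ of the wave equation. Apart from this secular term, each monomial $\mathfrak a$ has a coefficient $e^{-\mathrm i\varpi t}u_{\mathfrak a}(x)$, where $\varpi$ is its linear frequency and $u_{\mathfrak a}$ is a trigonometric polynomial.

For proper divisors of degree at least $3$, the equation reads $(\varpi^2+\partial_{xx}-1)u_{\mathfrak a}=(u^3)_{\mathfrak a}$, and the operator is invertible by the preceding paragraph. For $\mathfrak a=X_0X^5Y^5$, it shows that $2c\,\omega_{n+3}^{1/2}$ is the coefficient of $\sin j_{n+3}x$ in $(u^3)_{\mathfrak a}$.

Expand all sines into exponentials. The only way to obtain the wave number $j_{n+3}$ from the eleven factors is $5j_{n+2}+5j_{n+1}-j_n$. With these signs the symbols are computed from $\omega_n\omega_{n'}-j_nj_{n'}=1,3,17$ for $|n-n'|=0,1,2$. After rescaling $X$ and $Y$, the recursion becomes
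$$\frac{a^2+6ab+b^2-1}{8}\,U_{ab}=(U^3)_{ab},\qquad \frac{a^2+6ab+b^2-6a-34b}{8}\,V_{ab}=3(U^2V)_{ab}.\tag{3.4}$$
Here $U=X+Y+\cdots$ is odd and symmetric, $V=1+\cdots$ is even, and the subscripts are the exponents of $X$ and $Y$. Hence $c$ is a nonzero real absolute constant times $(U^2V)_{55}\prod\omega_j^{-|\beta^n_j|/2}$. The same argument with $X_0X^6$ shows that the coefficient of $z^{\alpha^n}$ is proportional to $(U^2V)_{60}$.

The recursion gives
$$U_{30}=U_{50}=1,\quad U_{21}=\tfrac32,\quad U_{41}=\tfrac{21}{10},\quad U_{32}=\tfrac{11}4,\quad U_{52}=\tfrac{243}{55},$$
$$V_{20}=-3,\quad V_{02}=-\tfrac38,\quad V_{40}=3 .$$
Thus $(U^2V)_{60}=3+2V_{20}+V_{40}=0$.

In the computation of $(U^2V)_{55}$, the divisors for $U$ are $1,2,3,5,6,11,12,20$, and $11$ occurs only for $U_{52}=U_{25}$. The divisors for $V$ are $-1,-3,-4,-6,-8,-10,-15$. By counting degrees, $(U^2V)_{55}$ is an affine function of $U_{52}$, and its coefficients have denominators prime to $11$. The derivatives with respect to $U_{52}=U_{25}$ are

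| $(U^2)_{53}$, $(U^2)_{35}$ | $U_{54}$, $U_{45}$ | $(U^2)_{55}$ | $V_{53}$ | $V_{35}$ |
|---|---|---|---|---|
| $2$ | $3/20$ | $23/5$ | $-6$ | $-3/4$ |

The slope is therefore $\frac{23}5+2V_{20}+2V_{02}-6-\frac34=-\frac{89}{10}$. Since $11$ divides neither $89$ nor $243$, it divides the denominator of $(U^2V)_{55}$. So $(U^2V)_{55}\ne0$. $\square$

## 4. Proof for Theorem 2.1

Fix $s\ge s_0$, let $L$ be a large integer, and put
$$B=\eta^L,\qquad\rho=B^{-13s/3}.$$
We will choose absolute constants $n_1\gg n_0\ge n_*+rg$. Let $\ell_1=n_0+1$, $\ell_2=n_0+5$ and $\ell_i=n_1+4i$ for $3\le i\le L$. Define
$$\kappa^1=\beta^{\ell_1},\qquad\kappa^2=\beta^{\ell_2},\qquad\kappa^i=\beta^{\ell_i}+\beta^{17L+i}\quad(3\le i\le L),\qquad\varphi_i=\kappa^i\cdot\theta,$$
and let $\Lambda$ be the lattice generated by the $\kappa^i$.

The *low* levels are $n_0$ and the disjoint *blocks* $\{\ell_i,\dots,\ell_i+3\}$. The *high* levels are $17L+3,\dots,18L+3$. Low and high modes are called *occupied*, and $z^\perp$ collects all the others. Let $\mathcal N$ be the set of levels in $[n_0-rg,\,18L+3+rg]$, and let $J\asymp B^{18}$ be its largest frequency.

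From now on, $C$ and the constants in $O(\cdot)$ are independent of $s$ and $L$. Only finitely many exponents $C$ occur, and we take $s_0$ so large that always $J^C\le\rho^{-1/10}$. Constants $C_s$ depending on $s$ are absorbed by taking $L$ large.

**Step 1. The chaotic subsystem.** Consider actions supported on the low levels. In each block, the last three values $y_n$ are *free variables*. We determine $y_{\ell_i}$ and $y_{n_0}$ by
$$\sum_n\beta^{\ell_i}_ny_n/\omega_n=4S(\kappa^i),\qquad M=1.\tag{4.1}$$
Then $\Omega_{\kappa^i}=0$ for all $i$. Let $\omega_{\ell_i}y_{\ell_i+1}$ and $\omega_{\ell_i}y_{\ell_i+2}$ lie in $[1,2]$, and $\omega_{\ell_i}y_{\ell_i+3}$ in $[0,2]$. For $n_0$ large, $S(\kappa^i)=O(\omega_{\ell_i}^{-3})$ gives $y_{\ell_i}\asymp1/\omega_{\ell_i}$ and $y_{n_0}\in[\frac12,1]$.

Put $Q_{ij}=Q(\kappa^i,\kappa^j)$ and $A_i=2c_*y^{[\kappa^i]}$ for $i,j\in\{1,2\}$. For $n_0$ large, $Q_{11}<0$. Also $Q_{12}\ne0$ by Lemma 3.1(iii). The first two blocks will follow, in a slow time $\sigma$, the Hamiltonian
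$$\mathcal H=\frac12\sum_{i,j=1}^2Q_{ij}p_ip_j+\nu_2p_2+A_1\cos\varphi_1+A_2\cos\varphi_2 .\tag{4.2}$$
For $A_2=0$ and $p_2=0$ this is a pendulum. Let $\mathcal H_0$ be the energy of its separatrix. For large $\nu_2$ and small $A_2$, we have $\partial_{p_2}\mathcal H>0$ near the separatrix. Let $\Pi$ be the return map to the section $\{\varphi_2=0,\ \mathcal H=\mathcal H_0\}$, in the coordinates $\xi=(p_1,\varphi_1)$. It has a saddle point $O$.

Attach to (4.2) a passive phase $\psi$ with
$$\frac{d\psi}{d\sigma}=\nu+bf(p),\qquad f(p)=S(\kappa^1)p_1+S(\kappa^2)p_2 .$$
Over one return starting from $\xi$, let $\Phi(\xi)$ be the increment of $\psi$, and let $F(\xi)=\int e^{\mathrm i(\psi(\sigma)-\psi(0))}d\sigma$. Define
$$\gamma=\frac{F(O)}{e^{\mathrm i\Phi(O)}-1},\qquad G=F-\gamma\,(e^{\mathrm i\Phi}-1),$$
so that $G(O)=0$. For an orbit $(\xi_l)_{l\in\mathbb Z}$ homoclinic to $O$, put
$$\mathcal M=\sum_lG(\xi_l)e^{\mathrm i\psi_l},\qquad\psi_0=0,\quad\psi_{l+1}=\psi_l+\Phi(\xi_l).$$

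**Lemma 4.1.** *There are $\nu_2$, $b_0>0$ and a compact box, with nonempty interior, of positive values of the six free variables of the first two blocks, on which the following holds uniformly. The point $O$ has a transverse homoclinic orbit $(\xi_l)$. Moreover $|\mathcal M|\ge|b|/C$ whenever $|b|\le b_0$ and $|\Phi(O)-\pi|\le0.1$.*

*Proof.* Fix five of the variables and let $y_{\ell_2+3}\to0$. Then $A_2\to0$, while $A_1\neq0$ is fixed. On the energy level, with $\varphi_2$ as time, the motion has the periodic Hamiltonian $-p_2$. Its derivative with respect to $A_2$ at $A_2=0$ is $\cos\varphi_2/\partial_{p_2}\mathcal H$, and $\partial_{p_2}\mathcal H=\nu_2+Q_{12}p_1$ on the separatrix. After an integration by parts, the Melnikov function is a nonzero multiple of
$$\phi\mapsto\operatorname{Im}\Big[e^{\mathrm i\phi}\int_{\mathbb R}p_1(\sigma)\,e^{\mathrm iQ_{12}\int_0^\sigma p_1}\,e^{\mathrm i\nu_2\sigma}\,d\sigma\Big].$$
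Here $p_1(\sigma)$ is the separatrix solution, a multiple of a hyperbolic secant. The integral is analytic in $\nu_2$ and not identically zero, so we can fix a large $\nu_2$ where it does not vanish. The Melnikov function then has simple zeros. By Melnikov's theorem [19, §§4.5, 4.8], for small $A_2\neq0$ there is a transverse homoclinic orbit, which tends to a separatrix orbit as $A_2\to0$.

For $b=0$ we have $G\equiv0$, so $\mathcal M=b\mathcal M_1(\nu)+O(b^2)$. For $A_2=0$ we have $\gamma=1/(\mathrm i\nu)$ and $G=-\frac b\nu\int fe^{\mathrm i(\psi-\psi(0))}d\sigma$. Hence
$$\mathcal M_1(\nu)=-\frac{S(\kappa^1)}\nu\int_{\mathbb R}p_1(\sigma)e^{\mathrm i\nu\sigma}d\sigma ,$$
which never vanishes. The series for $\mathcal M$ and its derivatives in $b$ converge exponentially and uniformly. So $\mathcal M_1$ stays away from zero for small $A_2$ and $\nu$ in the relevant compact interval. A small box around such a choice of the variables has the required properties. $\square$

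For $i\ge3$ put $b_i=\frac32S(\kappa^i)$. For $n_1$ large, Lemma 3.1(iii) gives $J^{-C}\le|b_i|\le b_0$. In the blocks $i\ge3$, we let all three free variables range over $[1,2]/\omega_{\ell_i}$.

**Step 2. Non-resonance.** Let $\mathcal K$ be the set of $k\notin\Lambda$ supported in $\mathcal N$ with $|k|\le r$.

**Lemma 4.2.** *The free variables can be chosen so that $|\Omega_k|\ge J^{-C}$ for all $k\in\mathcal K$.*

*Proof.* Put $k'=k-\sum k_{\ell_i}\kappa^i$. Then $0<|k'|\le25r$, the vector $k'$ vanishes at every $\ell_i$, and $\Omega_k=\Omega_{k'}$ is an affine function of the free variables. There are three cases.

- If $k'_{n_0}\ne0$, choose a block $i$ on which $k'$ vanishes. Increasing $y_{\ell_i+1}$ increases $y_{\ell_i}$, and so decreases $y_{n_0}$ at a rate at least $1$. The corresponding partial derivative of $\Omega_k$ has modulus at least $1/(3J)$.
- If $k'_{n_0}=0$ and $k'$ is nonzero at a free level, the same bound holds for that variable.
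- Otherwise $\Omega_k=\frac32S(k')$, and Lemma 3.1(iii) applies.

Each free variable ranges over an interval of length at least $1/J$. In the first two cases, $\{|\Omega_k|<J^{-4}\}$ thus has relative measure at most $6J^{-2}$. Finally, $\#\mathcal K\le(CL)^r\le J$. $\square$

Denote the resulting actions by $I^0$. From now on $A_1$ and $A_2$ are evaluated at $I^0$.

**Step 3. A second normal form.** We normalize $\sum\rho^{2e}Z_{2e+4}$ with respect to $Z_4$. For $e=1,\dots,R-1$ in turn, let $K_{e,k}$ be the part with harmonic $k$ of the current coefficient of $\rho^{2e}$. Apply the time-one flow of $\rho^{2e}\chi_e$, where
$$\chi_e=\sum_{k\in\mathcal K}\frac{\mathrm iK_{e,k}}{\Omega_k},\qquad\{Z_4,\chi_e\}=-\sum_{k\in\mathcal K}K_{e,k}.$$
Let $\mathcal T_2$ be the composition of these flows, and $\mathcal T=\mathcal T_1\circ\mathcal T_2$.

Brackets add harmonics and powers of $\rho$, and division by $\Omega_k$ changes neither. So every term of order $\rho^{2e}$ is built from *ancestors*. These are monomials of $Z_{2e_1+4},Z_{2e_2+4},\dots$ with $e_l\ge1$ and $\sum e_l=e$, whose harmonics add up to the harmonic of the term. In particular all harmonics are resonant, so $H_2$ is unchanged, and for $e<R$ they have length at most $6e\le r$.

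All functions that occur, including those in the Taylor remainders, are sums of at most $J$ terms $P/(\Omega_{k^1}\cdots\Omega_{k^d})$. Here $k^l\in\mathcal K$, and $P\in\mathcal P$ has coefficients at most $J^C(j^*)^a$. Indeed, the bracket with $\Omega_k$ only multiplies each monomial by a bounded number. The degrees, $d$ and $a$ are bounded in terms of $R$.

Fix $s_1\ge a+2$, also for the polynomials of section 3. Work in a $J^{-C}$-neighbourhood of the torus $\{I=I^0\}$ in $\ell^2_{s_1}$, small enough that $|\Omega_k|\ge J^{-C}$ still holds. By (3.1) and Cauchy's estimates, the gradients of these functions and their derivatives are bounded there by $J^C$, both in $\ell^2_{s_1}$ and in $\ell^2_{s_1-1}$. Moreover their gradients are bounded in $\ell^2_{s'}$ by $C_{s'}J^C\|z\|_{s'}$ for every $s'\ge s_1$.

Each flow thus moves points by at most $\rho^2J^C$. The map $\mathcal T$ preserves smoothness, and
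$$\tfrac12\|z\|_{s'}\le\|\mathcal Tz\|_{s'}\le2\|z\|_{s'},\qquad s_1\le s'\le s.\tag{4.3}$$
Taylor's formula along the flows gives $H\circ\mathcal T=H_2+\rho^2K+\mathcal R$, where $\nabla\mathcal R$ and its derivative are $O(\rho^{200})$ in both spaces.

Each harmonic of $K$ either lies in $\Lambda$ or is not supported in $\mathcal N$. In the second case it has a cluster without occupied modes, so by Lemma 3.1 the term has degree at least $5$ in $z^\perp$. Therefore
$$K=K^0+\sum_{j\text{ not occupied}}K^j|z_j|^2+O\big(J^C\|z^\perp\|_{s_1}^3\big),\tag{4.4}$$
with the corresponding bounds for the gradient and its derivative. Here $K^0$ and the $K^j$ are real functions of the occupied modes.

**Step 4. The resonant terms.** We call a function of the occupied actions *regular* if it is smooth up to vanishing high actions, and its derivatives of order at most three are bounded by $J^C$.

**Lemma 4.3.** *We have*
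$$K^0=\bar K(I)+2c_*\rho^8\sum_{i=1}^2y^{[\kappa^i]}\cos\varphi_i+\rho^{10}K'(I,\varphi_1,\varphi_2)-\rho^{16}\sum_{i\ge3}\Gamma_i\cos\varphi_i+\rho^{18}K'',$$
*where $\rho^{-2}(\bar K-Z_4)$ and $K'$ are regular. With $\beta=\beta^{\ell_i}$ and $\beta'=\beta^{17L+i}$,*
$$\Gamma_i=\tfrac32c_*^2\,S(\beta)S(\beta')\big(\Omega_\beta^{-2}+\Omega_{\beta'}^{-2}\big)\,y^{[\kappa^i]}.$$
*The function $K''$ is a sum of at most $J$ regular multiples of $y^{[k]}e^{-\mathrm ik\cdot\theta}$, where $k=\sum c_i\kappa^i$ and $c_i\ne0$ for some $i\ge3$. For such an $i$, the high part of $k$ is $\pm\beta^{17L+i}$ or has length at least $14$.*

*Proof.* The $\chi_e$ depend on the modes outside $\mathcal N$ only through their actions. So setting these modes to zero commutes with Step 3, and only ancestors supported in $\mathcal N$ contribute to $K^0$. By Lemmas 3.1 and 3.3, such an ancestor with nonzero harmonic has $e_l\ge3$.

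A term of order $\rho^{2e}$ with $e\le4$ has at most one such ancestor. Its harmonic has length at most $12$, with equality only if the term is a monomial of $Z_{12}$. Nonzero elements of $\Lambda$ have length at least $12$, with equality only for $\pm\kappa^1$ and $\pm\kappa^2$. This gives the terms in $\varphi_1$ and $\varphi_2$.

Now let $c_i\neq0$ for some $i\ge3$. The high part of $k$ is a nonzero multiple of $(1+X)(1-6X+X^2)$, so Lemma 3.1(ii) gives the last assertion. It also shows that $|k|\ge24$, with equality only for $k=\pm\kappa^i$.

A term with $e\le8$ has at most two ancestors with nonzero harmonic, so its harmonic has length at most $2e+8$. Thus such a $k$ first occurs for $e=8$. Then $k=\pm\kappa^i$, and there are exactly two ancestors, whose product is $z^{\pm\kappa^i}$. The low and high parts of each ancestor are resonant, so each has length $0$ or at least $8$. Neither $\beta$ nor $\beta'$ can therefore be split. As both ancestors have degree at most $14$, for $k=\kappa^i$ they are the terms $P$ and $P'$ of $Z_{12}$ with harmonics $\beta$ and $\beta'$.

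These are removed by $\chi_4$ and have no variable in common. Their second order contribution is
$$\tfrac12\{P,\mathrm iP'/\Omega_{\beta'}\}+\tfrac12\{P',\mathrm iP/\Omega_\beta\}=-\tfrac12Q(\beta,\beta')\big(\Omega_\beta^{-2}+\Omega_{\beta'}^{-2}\big)PP'.$$
Adding the complex conjugate and using (3.3) gives $\Gamma_i$. $\square$

**Step 5. The return map.** Put $\nu_1=0$. For $i\ge3$, choose $\nu_i$ so that the passive phase with parameters $(\nu_i,b_i)$ has
$$\Phi_i(O)=\pi+2\pi\cdot10^{-i}.$$
Let $\gamma_i$, $G_i$, $\mathcal M_i$ be the associated quantities. By Lemma 4.1, $|\mathcal M_i|\ge J^{-C}$.

Vary the $y_{\ell_i}$ and keep $M=1$ by adjusting $y_{n_0}$. The Jacobian of $(\Omega_{\kappa^i})_i$ is then diagonal, with entries $-3/(8\omega_{\ell_i})$. The contraction principle gives low actions $I^*=I^0+O(\rho^2J^C)$ with
$$\kappa^i\cdot\nabla\bar K(I^*)=\rho^4\nu_i,\qquad1\le i\le L.$$
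Let $I^{\rm in}$ equal $\rho^6$ at the levels $17L+4$ and $17L+5$, equal $\rho^{13/2}$ at the other high levels, and vanish elsewhere. Write the occupied actions as
$$I=I^*+I^{\rm in}+\rho^4(p_1\kappa^1+p_2\kappa^2)+\rho^6\sum_{i\ge3}\lambda_i\kappa^i+E,\qquad E_{\ell_1}=\dots=E_{\ell_L}=0.$$
Also put $\mathcal E=\rho^{-8}\big(K^0-\bar K(I^*+I^{\rm in})\big)-\mathcal H_0$.

We consider solutions with $z^\perp=0$, $E=0$ and $\mathcal E=0$ at $t=0$. We follow them for $t\le\rho^{-53}$, as long as $p$ is bounded and
$$\max_i|\lambda_i-10^{-i}\vartheta|\le\rho\quad\text{for some }\vartheta\in[0,1].\tag{4.5}$$
The high part of $\sum_{i\ge3}10^{-i}\kappa^i$ has entries of modulus less than $10^{-2}$. They are positive except at the levels $17L+4$ and $17L+5$, because $1-\frac5{10}-\frac5{100}>0$. So under (4.5) the high actions lie in $[\frac12\rho^{13/2},2\rho^6]$, as long as $|E|\le\rho^{100}$.

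The quadratic part of (4.4) preserves every $|z_j|$ in $z^\perp$, so
$$\tfrac{d}{dt}\|z^\perp\|_{s_1}\le J^C\|z^\perp\|_{s_1}^2+C\rho^{200}.$$
Hence $\|z^\perp\|_{s_1}\le\rho^{146}$. The occupied actions and angles then obey the equations of $H_2+\rho^2K^0$ up to errors $O(\rho^{190})$. These equations conserve $E$ and $\mathcal E$, so both stay $O(\rho^{120})$.

In the time $\sigma=\rho^6t$, Lemma 4.3 and Taylor's formula give $\mathcal E=\mathcal H-\mathcal H_0+O(\rho)$ and
$$\begin{aligned}\dot p_i&=A_i\sin\varphi_i+O(\rho),&\dot\varphi_i&=\nu_i+Q_{i1}p_1+Q_{i2}p_2+O(\rho),&&i=1,2,\\ \dot\lambda_i&=-\mu_i(\lambda)\big(\sin\varphi_i+O(\rho)\big),&\dot\varphi_i&=\nu_i+b_if(p)+O(\rho),&&i\ge3.\end{aligned}\tag{4.6}$$
Here $\mu_i$ is $\rho^6\Gamma_i$ evaluated at $p=0$ and $E=0$. The high part of $\kappa^i$ has length $12$, so Lemmas 3.1(iii) and 4.2 give
$$\rho^{45}J^{-C}\le|\mu_i|\le\rho^{42}J^C.\tag{4.7}$$
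To check the error in $\dot\lambda_i$, note that the terms of $K''$ with high part $\pm\beta^{17L+i}$ have relative size $\rho^2J^C$. Its other terms involving $\varphi_i$ have size $\rho^{18+42}J^C$, whereas $\rho^{16}|\Gamma_i|\ge\rho^{55}J^{-C}$.

We also need derivatives. Collect the remaining variables, with weights, in
$$\zeta=\big(\rho^{-20}\lambda,\ \rho^{-20}E,\ \rho^{-20}\mathcal E,\ \rho^{20}\theta,\ z^\perp\big).$$
We use maximum norms for the finite vectors and the $\ell^2_{s_1-1}$ norm for $z^\perp$. Let a prime denote the derivative along a $C^1$ family of our solutions, and put $\Delta=|p'|+|\varphi'|+|\zeta'|$. Then the errors in the equations for $p$ and $\varphi$, and in the formula for $\mathcal E$, have derivatives $O(\rho\Delta)$. Moreover
$$|\dot\zeta|=O(\rho),\qquad\tfrac d{d\sigma}|\zeta'|=O(\rho\Delta).\tag{4.8}$$
These bounds follow from four observations.

- Differentiating with respect to a high action costs at most $\rho^{-7}$, while the high actions satisfy $|I'|\le C\rho^{20}\Delta$.
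- The function $K^0$ depends on $\theta$ only through $\varphi$. It gives $\dot\lambda=O(\rho^{41})$ and $\dot\theta=O(\rho^{-7})$, with the same bounds times $\Delta$ for the derivatives.
- The diagonal part of the equation for $(z^\perp)'$ preserves its norm.
- All other terms and their derivatives are $O(\rho^{130})$ before scaling, and the scalings and weights cost less than $\rho^{-60}$.

On the section $\varphi_2=0$, the value of $p_2$ is determined by $\mathcal E$ and the other variables. Put $\psi=(\varphi_3,\dots,\varphi_L)$ and
$$\tilde\lambda_i=\lambda_i+\mu_i(\lambda)\operatorname{Im}(\gamma_ie^{\mathrm i\varphi_i}).$$
Integrating (4.6) over one return, which takes a bounded time $\sigma$, we obtain
$$\begin{aligned}\xi^{\rm new}&=\Pi(\xi)+O(\rho),\qquad\varphi_i^{\rm new}=\varphi_i+\Phi_i(\xi)+O(\rho),\\ \tilde\lambda_i^{\rm new}&=\tilde\lambda_i-\mu_i(\lambda)\big[\operatorname{Im}\big(e^{\mathrm i\varphi_i}G_i(\xi)\big)+O(\rho)\big].\end{aligned}\tag{4.9}$$
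The first line may be differentiated along a family on the section, with errors $O(\rho\Delta)$. By (4.8), also $|(\zeta^{\rm new})'|\le|\zeta'|+O(\rho\Delta)$.

**Step 6. Steering.** The closure $\Sigma=\{O\}\cup\{\xi_l\}$ of a transverse homoclinic orbit is a compact hyperbolic set, and so has an adapted norm [20, Ch. 6]. Thus at each point of $\Sigma$ there are affine coordinates $(\xi^+,\xi^-)$ along the unstable and stable directions. In these, $D\Pi$ is diagonal with entries of modulus at least $a_0>1$ and at most $1/a_0$, respectively.

Put $\delta=\rho^{1/2}$. A $C^1$ curve of states on the section, reached by solutions as in Step 5, is *admissible at* $\xi^\circ\in\Sigma$ if it is parametrized by $\xi^+\in[-\delta,\delta]$ and
$$|\xi^-|\le\delta,\qquad|(\xi^-)'|\le1,\qquad|\psi'|\le C_0,\qquad|\zeta'|\le1 .$$

*If $\xi^\circ,\xi^{\circ\circ}\in\Sigma$ and $|\Pi(\xi^\circ)-\xi^{\circ\circ}|\le\rho$, then the image of a curve admissible at $\xi^\circ$ contains a curve admissible at $\xi^{\circ\circ}$.*

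Indeed, by (4.9) the $\xi$-component of the return map differs from the diagonal linear map by $O(\rho)=o(\delta)$, and by $o(1)$ in its derivative along the curve. So the image crosses $|\xi^+|\le\delta$ and stays in $|\xi^-|\le\delta$. The component $(\xi^+)'$ is multiplied by at least $a_0-o(1)$ in modulus. The other three derivatives become at most $1/a_0+o(1)$, $C_0+C$ and $1+o(1)$. This proves the claim, for a fixed $C_0>2C/(a_0-1)$.

We start with the curve at $O$ given by $\xi^-=0$, $\psi=0$, $\lambda=0$, $E=0$, $\mathcal E=0$ and $z^\perp=0$, with all angles zero except $\theta_{\ell_1}=\varphi_1$. It is admissible.

Choose $q=O(\log(1/\rho))$ with $|\xi_l-O|\le\rho$ for $|l|\ge q$. Let $P<10^L$ be a nonnegative multiple of $100$. A *cycle* starts at $O$, stays there for $P$ returns, visits $\xi_{-q},\dots,\xi_q$, and ends at $O$. It has at most $J$ returns. By the claim, every curve admissible at $O$ has a subarc which follows the cycle within $O(\delta)$ and ends as a curve admissible at $O$.

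Let $\varphi_i^\circ$ be the phases at the midpoint of the starting curve. By (4.9), all points of the subarc arrive near $\xi_0$ with the phases
$$\varphi_i=\varphi_i^\circ+(P+1)\Phi_i(O)+\sum_{l=-q}^{-1}\Phi_i(\xi_l)+O(J\delta).$$
During the cycle, $\mu_i$ changes by a relative amount $O(\rho)$. Since $G_i(O)=0$, the total increment of $\tilde\lambda_i$ is
$$-\mu_i\big[\operatorname{Im}(\mathcal M_ie^{\mathrm i\varphi_i})+O(J^2\delta)\big].$$

Now $P\Phi_i(O)\equiv2\pi P\,10^{-i}$ modulo $2\pi$, and this depends only on the last $i$ decimal digits of $P$. Choose these digits successively for $i=3,\dots,L$. We can then put each $\mathcal M_ie^{\mathrm i\varphi_i}$ within an angle $\pi/10+o(1)$ of either imaginary half-axis, as we wish. So *the signs of all the increments can be prescribed independently*. By (4.7), their moduli lie between $\rho^{45}J^{-C}$ and $\rho^{42}J^C$.

We perform $N_0=\lceil\rho^{-46}\rceil$ cycles. After $l$ cycles, put $d_i=\tilde\lambda_i-10^{-i}l/N_0$. Because $|\zeta'|\le1$, the quantity $d_i$ varies by at most $\rho^{20}$ along the current curve. Give the next increment the sign opposite to that of $d_i$ at the midpoint.

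The bound $|d_i|\le\rho^{10}$ then persists. If $|d_i|\ge\frac12\rho^{10}$ at the midpoint, then $|d_i|$ decreases at every point, since the increment exceeds $1/N_0$. Otherwise the step is too small to violate the bound.

Hence (4.5) holds throughout, with room to spare, and $p$ stays bounded. The total time is at most $CN_0J\rho^{-6}\le\rho^{-53}$, so the estimates of Step 5 remain valid. Any point of the final curve yields a solution with $\lambda_L\ge\frac12\,10^{-L}$ at some time $T\le\rho^{-53}$. Since $10<\eta^2$, it satisfies
$$|z_{18L+3}(T)|\ge\rho^3B^{-1}.\tag{4.10}$$

**Step 7. The Sobolev norms.** At $t=0$ only finitely many normalized coordinates are nonzero, so the solution is smooth. The low modes have actions $O(1)$ and frequencies $O(B^4)$. Since $\rho^3=B^{-13s}$,
$$\|z(0)\|_s\le C_s\big(B^{4s}+\rho^3B^{17s}+\rho^{13/4}B^{18s}\big)\le C_sB^{4s}.$$
By (4.3), $\|\mathbf w(0)\|_s\le C_s\rho B^{4s}=C_sB^{-s/3}$. By (4.3) and (4.10), for $s_0$ and $L$ large,
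$$\|\mathbf w(T)\|_{0.99s}\ge C_s^{-1}\rho^4B^{-1}B^{18(0.99s-1/2)}\ge B^{0.4s}.$$
Given a small $\varepsilon$, take the least $L$ with $C_sB^{-s/3}\le\varepsilon$. Then $B^{s/3}\asymp1/\varepsilon$, with constants depending on $s$. Hence $B^{0.4s}\ge1/\varepsilon$ and $T\le B^{689s/3}\le\varepsilon^{-700}$. This proves Theorem 2.1. $\square$

## 5. Extensions

### 5.1. To uniform error bounds

For even $N$, let $h=2\pi/N$ and $Y_N=\operatorname{span}\{e^{\mathrm ilx}:-N/2\le l<N/2\}$. Suppose that the solution of (1.1) is bounded in $H^s\times H^{s-1}$. Then [5] bounds the $H^1\times L^2$ error of the time-splitting Fourier method, up to the time $O(1/\varepsilon^2)$, by $Ch^{s-1}$ plus terms that tend to zero with the time step. No such bound holds on all polynomial time scales.

**Theorem 5.1.** *Let $s\ge s_0$ and let $\varepsilon$ be small. There are a smooth solution of (1.1) with $\|\mathbf u(0)\|_s\le1$, a time $T\le\varepsilon^{-700}$ and an even $N\ge c_s\varepsilon^{-1/(s-1)}$ such that*
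$$\|u(T)-f_0\|_{H^1}+\|\partial_tu(T)-f_1\|_{L^2}\ge\varepsilon^{-1}N^{1-s}\qquad\text{for all }f_0,f_1\in Y_N .$$
*Thus every method with values in $Y_N$ has an error of at least $c_sh^{s-1}/\varepsilon$ at this time, whatever its time step.*

*Proof.* Take $u=w/\varepsilon$ from Theorem 2.1, so that $\|\mathbf u(T)\|_{0.99s}\ge\varepsilon^{-2}$. Suppose that the inequality fails for every even $N$. Then the modes $|j|\asymp2^l$ contribute at most $C_s\varepsilon^{-1}2^{-0.01sl}$ to this norm. Summing over $l$ gives $\varepsilon^{-2}\le C_s\varepsilon^{-1}$, which is false for small $\varepsilon$. The lower bound on $N$ follows by taking $f_0=f_1=0$ and using conservation of energy. $\square$

### 5.2. To higher dimensions and other masses

Solutions may be taken independent of additional space variables. So Theorem 2.1 holds on every periodic box with one side of length $2\pi$, including the domain $(0,1)\times(0,2\pi)$ used in the experiments of [5]. For a positive integer $l$, the function $l\,w(lx,lt)$ solves (1.2) with $m=l^2$. Hence (1.3) fails whenever $m$ is a perfect square.

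## 6. Conclusions

Almost global stability was shown to fail for the cubic NKGE with mass one on the circle. In every sufficiently high Sobolev norm, small solutions can become large in a polynomial time whose exponent is independent of the regularity. The exceptional masses in the known stability theorems therefore cannot all be removed, and uniform spectral error bounds for (1.1) cannot hold on all polynomial time scales. The proof does not decide whether every rational mass is exceptional, nor whether the growth can occur for one smooth initial profile independent of $\varepsilon$.
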